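\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{conjecture}{Conjecture}
\newcommand{\ch}[2]{\langle #1,#2\rangle}

\title{Hitting Times for Hamilton Cycles\\ in Percolated Vertex-Transitive Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a connected vertex-transitive graph of order $n$ and degree $d\ge(\log n)^C$, and reveal its edges in a uniformly random order. We prove that, with high probability, a Hamilton cycle appears at the very step at which the minimum degree reaches two. More generally, for fixed $k$, there are $k$ edge-disjoint Hamilton cycles as soon as the minimum degree reaches $2k$. The only hosts excluded are those that become disconnected, or turn bipartite, after deleting an invariant subgraph of bounded degree; some such exclusion is necessary. No expansion is assumed, and all edge-transitive and all vertex-primitive hosts of this degree are covered. In particular, if $p=(\log n+\log\log n+c)/d$, then
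\[
 \mathbb P(G_p\text{ is Hamiltonian})\longrightarrow e^{-e^{-c}},
\]
exactly as for the complete graph.
\end{abstract}

\section{Introduction}

A graph is \emph{vertex-transitive} when its automorphism group has a single orbit on vertices. The central question about cycles in such graphs is the following.

\begin{conjecture}[Lov\'asz~\cite{Lov}]
A connected vertex-transitive graph always contains a Hamilton path.
\end{conjecture}

Write $n$ for the order and $d$ for the degree. For large $n$, Hamilton cycles were found by Christofides, Hladk\'y, and M\'ath\'e~\cite{CHM} when $d=\Omega(n)$, and by Bedert, Dragani\'c, M\"uyesser, and Pavez-Sign\'e~\cite{BDMP} in Cayley graphs with $d\ge n^{1-c}$. Christoph, Hunter, and Sudakov~\cite{CHS} obtained almost spanning cycles at polylogarithmic degree. Ma and Zhao~\cite{MZ} obtained them whenever $d\to\infty$.

Let $G_p$ be obtained from $G$ by keeping edges independently with probability $p$.

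\begin{conjecture}[\cite{BDMP}]\label{conj:perc}
For some absolute constant $K$, if $G$ is a connected Cayley graph and $pd\ge K\log n$, then $G_p$ is Hamiltonian with high probability.
\end{conjecture}

Brada\v c and Janzer~\cite{BJ} proved Hamiltonicity when $pd\ge((n/d)\log n)^{K}$. At the conjectured density, Cao, Lu, and Zhao~\cite{CLZ} found perfect matchings (for even $n$) and many edge-disjoint $2$-factors in every connected vertex-transitive host. They singled out the merging of cycles as the missing step. They also asked, for matchings, when vertices of small degree are the only obstruction.

For $G=K_n$ the picture is exact. Koml\'os and Szemer\'edi~\cite{KS} determined the limiting probability of Hamiltonicity. Bollob\'as~\cite{Bol} and Ajtai, Koml\'os, and Szemer\'edi~\cite{AKS} showed that the random graph process becomes Hamiltonian when its minimum degree reaches two, and Bollob\'as and Frieze~\cite{BF} extended this to $k$ cycles. Such \emph{hitting time} theorems are also known for various dense or pseudorandom hosts~\cite{AK,CCIW,FK} and for the hypercube~\cite{CEGKO}. These hosts all expand, whereas a vertex-transitive graph of polylogarithmic degree can have diameter $n^{1-o(1)}$.

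We prove a hitting time theorem in this generality. The \emph{random subgraph process} on $G$ starts with no edges and adds those of $G$ in a uniformly random order. Call a connected vertex-transitive graph $G$ \emph{$K$-fragile} if it has an $\operatorname{Aut}(G)$-invariant edge set $W$ such that
\begin{enumerate}[label=(\roman*),nosep]
\item each vertex meets at most $K$ edges of $W$;
\item each component of $G-W$ has at most $Kd$ vertices;
\item $G-W$ is disconnected, or it is bipartite while $G$ is not.
\end{enumerate}

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following holds for every fixed $k\ge1$. Let $G$ be a connected vertex-transitive graph of order $n\to\infty$ and degree $d\ge(\log n)^C$ that is not $10^4k$-fragile. With high probability, the first graph of minimum degree $2k$ in the random subgraph process on $G$ contains $k$ edge-disjoint Hamilton cycles.
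\end{theorem}

\begin{corollary}\label{cor:limit}
For $G$ and $k$ as above, fixed $c\in\mathbb R$, and $p=(\log n+(2k-1)\log\log n+c)/d$,
\[
 \mathbb P(G_p\text{ has $k$ edge-disjoint Hamilton cycles})\longrightarrow\exp\bigl(-e^{-c}/(2k-1)!\bigr).
\]
\end{corollary}

If $d>K$, an edge-transitive host is not $K$-fragile, because $W$ would contain every edge. Neither is a vertex-primitive host, because (iii) gives a nontrivial block system. Proposition~\ref{prop:ring} shows that the conclusion of Theorem~\ref{thm:main} can fail for $1$-fragile hosts. For the hosts in the theorem, Conjecture~\ref{conj:perc} holds with the optimal constant $1+o(1)$. We do not settle that conjecture for degrees below $(\log n)^C$.

The difficulty is that the random graph has degree only about $\log n$, while each device for merging two cycles occupies a much larger power of $\log n$ vertices. We therefore have to cover the graph by paths far longer than its degree. Since the host need not expand, these paths must also cross its narrow cuts an almost prescribed number of times. Both requirements are met by a displacement process, for which we prove a nearly sharp product bound. The few remaining path ends are moved along short alternating paths into an absorbing network prepared in advance.

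Section~\ref{sec:prelim} sets up the tools and states a technical version of the theorem. Section~\ref{sec:link} links prescribed pairs of vertices, and Section~\ref{sec:process} analyses the displacement process. Section~\ref{sec:tech} proves the technical version, and Section~\ref{sec:main} deduces Theorem~\ref{thm:main}. The last section treats fragile hosts and lists open questions.

\section{Preliminaries}\label{sec:prelim}

Logarithms are natural, $n$ is large, and ``whp'' means with probability $1-o(1)$. The notation $a\ll b$ means that $a$ is at most a fixed power of $\log n$, and that $b$ is at least a fixed power of $\log n$ whose exponent is large enough in terms of the first. Chains are chosen from left to right. We omit immaterial roundings.

\subsection{Standard tools}

We use the Chernoff bounds in the following form. A sum of independent variables in $[0,b]$ with mean at most $\mu$ exceeds $2\mu$ with probability at most $e^{-\mu/3b}$. If the mean is at least $\mu$, it falls below $\mu/2$ with probability at most $e^{-\mu/8b}$. The same holds for adapted variables, with the sum of conditional means in place of the mean. By Freedman's inequality~\cite{Fre}, a martingale with jumps at most $1$ and predictable quadratic variation at most $v$ ever moves by $a\le v$ with probability at most $2e^{-a^2/4v}$.

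\begin{lemma}[Janson; see~\cite{JLR}]\label{lem:janson}
Choose each element of a finite set independently with probability $p$. Let $P,P'$ be independent copies of a random nonempty subset. The probability that no possible value of $P$ is entirely chosen is at most $\exp(-1/\Delta)$, where $\Delta=\mathbb E[p^{-|P\cap P'|}\mathbf 1_{P\cap P'\ne\emptyset}]$.
\end{lemma}

This is the usual inequality, with each set $A$ repeated in proportion to $\mathbb P(P=A)p^{-|A|}$.

\begin{theorem}[Haxell~\cite{Hax}]\label{thm:haxell}
Let $\mathcal F_1,\dots,\mathcal F_m$ be families of sets of size at most $h$. Suppose that for all nonempty $I\subseteq[m]$ and all sets $Y$ with $|Y|\le2h|I|$, some member of $\bigcup_{i\in I}\mathcal F_i$ avoids $Y$. Then there are pairwise disjoint $P_i\in\mathcal F_i$.
\end{theorem}

\begin{theorem}\label{thm:cuts}
Consider a multigraph on $N$ nodes.
\begin{enumerate}[label=\textup{(\roman*)},nosep]
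\item \textup{(Karger and Stein~\cite{KaSt})} If its edges have nonnegative weights and its minimum cut has weight $\lambda>0$, then for each integer $j\ge1$ at most $N^{2j}$ cuts have weight at most $j\lambda$.
\item \textup{(Bencz\'ur and Karger~\cite{BK})} Let $1/u_e$ be the largest edge-connectivity of a subgraph containing $e$. Then $\sum_eu_e\le N$, and every nonempty cut has $u$-weight at least $1$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Gale~\cite{Gale}]\label{thm:gale}
A digraph with capacities has a flow with prescribed net outflows $g$, summing to zero, if and only if $g(X)$ is at most the capacity leaving $X$ for every node set $X$. For integral data the flow can be taken integral.
\end{theorem}

Finally, for $m$ a power of two, the \emph{Bene\v s network}~\cite{Ben} is an acyclic digraph with $m$ inputs, $m$ outputs, $O(m\log m)$ nodes, and in- and outdegrees at most two. Any set of inputs can be joined to any equally large set of outputs by vertex-disjoint paths.

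\subsection{The double cover and small cuts}

Each vertex $v$ has an \emph{out-slot} $v^+$ and an \emph{in-slot} $v^-$. We identify an arc $u\to v$ with the pair $u^+v^-$. The double cover $\widehat G$ is the bipartite graph on the slots formed by both arcs of every edge of $G$. A perfect matching of the slots is a cover of the vertices by disjoint directed cycles, possibly of length two.

For a slot set $X$, let $\partial^+X$ be the set of arcs having only their out-slot in $X$. Define $\partial^-X$ similarly for in-slots, and put $\partial X=\partial^+X\cup\partial^-X$. For a function $g$ on slots, its \emph{charge} on $X$ is
\[
 \ch gX=\sum_{v^+\in X}g(v^+)-\sum_{v^-\in X}g(v^-).
\]
If $x$ is a weighting or a set of arcs, and $\deg x$ gives its total at each slot, then
\begin{equation}\label{eq:flux}
 \ch{\deg x}X=x(\partial^+X)-x(\partial^-X).
\end{equation}

A vertex-transitive graph $H$ of degree $D$, not necessarily connected, is \emph{$L$-solid} if every cut of a component of $\widehat H$ with at least $2L$ slots on each side has at least $LD$ arcs. The next lemma adapts the uncrossing argument of~\cite{CLZ}; see also~\cite{HJ}.

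\begin{lemma}\label{lem:atom}
Let a group $\Gamma$ act transitively on a graph $H$ of degree $D\ge8L$ that is not $L$-solid. Then there is a $\Gamma$-invariant edge set $W$ of degree less than $2L$ such that each component of $\widehat{H-W}$ has fewer than $LD$ slots, and at most half as many as a component of $\widehat H$. Every arc of $W$ joins two different such components.
\end{lemma}

\begin{proof}
In a component of $\widehat H$, call a set admissible if it and its complement have at least $2L$ slots. Choose an admissible $X$ minimizing $b=|\partial X|$, and then $|X|$. Thus $b<LD$, and $X$ is at most half of the component. A set $Y$ of at most $D/2$ slots has $|\partial Y|\ge|Y|D/2$, so $|X|>D/2$.

The group generated by $\Gamma$ and the exchange of signs is transitive on slots. Suppose that a translate $X'\ne X$ meets $X$. If $|X\setminus X'|\ge2L$, both differences are admissible, and
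$|\partial(X\setminus X')|+|\partial(X'\setminus X)|\le2b$ contradicts the choice of $X$. Otherwise $X\cap X'$ and $X\cup X'$ are admissible, and $|\partial(X\cap X')|+|\partial(X\cup X')|\le2b$ is again a contradiction.

So $X$ is a block. Each of its slots has exactly $b/|X|$ neighbours outside it, and $1\le b/|X|<2L$. Let $W$ consist of the edges whose arcs join different blocks.
\end{proof}

\subsection{Pieces, cells, and sparse sets}

Until Section~\ref{sec:main}, let $H$ be an $L$-solid graph of degree $D$ on a set $V$ of $n$ vertices, where $1\ll L\ll D$. All cuts are taken in $\widehat H$.

\begin{lemma}\label{lem:pieces}
There is a family of subgraphs of $\widehat H$, called \emph{pieces}, such that every slot lies in between $1$ and $20\log n$ pieces. Each piece $Q$ has minimum degree at least $D/4$, and
\begin{equation}\label{eq:exp}
 |\partial_QY|\ge\frac{D|Y|}{6\log n}\qquad\text{for }Y\subseteq V(Q),\ |Y|\le|Q|/2.
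\end{equation}
Each slot can be given a \emph{home} among the pieces containing it, so that every piece is the home of at least $2L$ slots.
\end{lemma}

\begin{proof}
Choose $Q\subseteq\widehat H$ maximizing $\psi=e(Q)/(|Q|\log(2n|Q|))$. Then $\psi\ge D/(4\log 2n)$. Comparison with $Q$ minus a slot gives minimum degree at least $e(Q)/|Q|\ge D/4$. Comparison with the two sides of a cut gives $|\partial_QY|\ge\psi|Y|\log2$, and hence \eqref{eq:exp}. Take the images of $Q$ under $\lceil6n\log n/|Q|\rceil$ independent random automorphisms of $\widehat H$, and then choose homes uniformly. The Chernoff bounds give the remaining claims.
\end{proof}

The slots with a given home form a \emph{cell}. A union of cells within one component of $\widehat H$ is \emph{coarse}. Put $\kappa(X)=|\partial X|/D$. For coarse $X$, solidity gives $\kappa(X)=0$ or $\kappa(X)\ge L$.

A \emph{test} is one of the following functions $w:V\to[0,1]$:
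\begin{itemize}[nosep]
\item the indicator of a neighbourhood in $H$;
\item for coarse $X$ with $\kappa(X)>0$, the function $w_X$ for which $2Dw_X(v)$ is the number of arcs of $\partial X$ at $v^+$ or $v^-$. Here $w_X(V)=\kappa(X)$.
\end{itemize}
A vertex set $Z$ is \emph{$\gamma$-sparse} if $w(Z)\le\gamma w(V)$ for every test. Such a set meets at most $2\gamma|\partial X|$ arcs of a coarse cut. By counting degrees, it has at most $4\gamma|Q|$ slots in a piece $Q$. A set of arcs is \emph{$\gamma$-thin} if it has at most $\gamma\kappa(X)$ arcs in $\partial X$ for every coarse $X$. For a set of edges, we count both arcs of each edge.

By Theorem~\ref{thm:cuts}(i), only $n^{O(j)}$ tests have $w(V)\le jL$. We will use the following consequence without further comment.

\begin{quote}
If $\theta\ll L$, and an event associated with each test $w$ fails with probability $O(e^{-w(V)/\theta})$, then whp all these events hold.
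\end{quote}

We also fix a \emph{forbidden} subgraph $R\subseteq H$, which has bounded maximum degree and is $(\log n)^2$-thin. It will contain the edges of previously found cycles.

\begin{lemma}\label{lem:frac}
Let $\gamma=(\log n)^{-4}$. Obtain $U$ from the set of all slots by deleting some slots of a $\gamma$-sparse vertex set. Suppose that $|\ch{1-1_U}X|\le\gamma\kappa(X)$ for all coarse $X$. Then $\widehat{H-R}[U]$ has a fractional perfect matching $x$ with $|Dx_e-1|\le1/\log n$ on every arc.
\end{lemma}

\begin{proof}
Let $J=\widehat{H-R}[U]$ and $g=1_U-(\deg J)/D$. Then $|g|=O(\gamma)$. Comparing $J$ with $\widehat H$ in \eqref{eq:flux} gives $|\ch gX|=O(\gamma\kappa(X))$ for every union of cells $X$.

Take $Y\subseteq U$ and put $b=|\partial_JY|$. Each $Q\cap J$ satisfies \eqref{eq:exp} with $7$ in place of $6$. Let $X$ be the union of the cells of those pieces $Q$ for which $Y$ contains more than half of $V(Q)\cap U$. Summing over the pieces gives $|Y\triangle(X\cap U)|=O(b\log^2n/D)$. It follows that $D\kappa(X)\le2|\partial_JX|=O(b\log^2n)$. Therefore
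\[
 |\ch gY|=O(\gamma b\log^2n/D)\le b/(D\log n).
\]
By Theorem~\ref{thm:gale}, $g=\deg\phi$ for a weighting $\phi$ of $J$ with $|\phi|\le1/(D\log n)$. Take $x=1/D+\phi$.
\end{proof}

\subsection{The technical theorem}

Fix a constant $c>0$ and put $r=\lfloor c\log n\rfloor$. A \emph{list} at $v$ is a sequence of $r$ independent uniform $H$-neighbours of $v$. A \emph{sprinkle} places an independent Poisson number of points, with mean $r/D$, on each arc of $\widehat H$. An edge is \emph{available} if it joins a vertex to an entry of one of its lists, or if one of its arcs carries a point.

\begin{theorem}\label{thm:tech}
Let $1\ll1/\delta\ll L\ll D$. Let $F$ be a union of disjoint nontrivial directed paths on $V$, whose edges need not lie in $H$. Suppose that
\begin{enumerate}[label=\textup{(F\arabic*)},nosep]
\item $V(F)$ is $\delta$-sparse;
\item $|\ch{\deg F}X|\le\delta\kappa(X)$ for every coarse $X$;
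\item $H$ becomes connected when the two ends of each path of $F$ are joined.
\end{enumerate}
Take seven lists at every vertex and four sprinkles, all independent. Then whp $F$ extends to an undirected Hamilton cycle by available edges outside $R$.
\end{theorem}

The exponents hidden in $\ll$ do not depend on $c$ or on the degree bound for $R$.

\section{Linking prescribed pairs}\label{sec:link}

\subsection{Branching}

\begin{lemma}\label{lem:branch}
Let $\ell\ll1/\gamma\ll L$, and partition $V$ into classes of size at most $\ell$. Let $A$ and $Z$ be $\gamma$-sparse. Give the vertices of $A$ independent lists, each possibly conditioned on an event of probability at least $1/2$. Then whp:
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item the union of the classes containing entries is $4r\ell\gamma$-sparse;
\item the edges from the vertices of $A$ to their entries are $8r\gamma$-thin;
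\item after discarding at most $r/16$ entries per list, the remaining entries avoid $Z$, lie in distinct classes, and give edges outside $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
A given vertex occurs as an entry at most $2r\gamma$ times in expectation. So, for a test $w$, the classes of the entries have expected total weight at most $2r\ell\gamma w(V)$, and each list contributes at most $r\ell$. The expected number of arcs in $\partial X$ is at most $4rw_X(A)\le4r\gamma\kappa(X)$. This gives (i) and (ii).

For (iii), reveal the lists in turn and discard greedily. While the bound in (i) holds, an unconditioned entry is discarded with conditional probability at most $1/\log n$. A list therefore loses more than $r/16$ entries with probability at most $2^{r+1}(\log n)^{-r/16}=n^{-\omega(1)}$.
\end{proof}

\subsection{Paths inside pieces}

Reserve three \emph{linking lists} at each vertex. Call $v$ \emph{poor} if, for some slot $a$ of $v$ and some piece $Q$ containing $a$, one of these lists has fewer than $r/8$ entries that give arcs of $Q$ at $a$. Vertices are poor independently, with probability $n^{-\Omega(1)}$. Hence whp the poor vertices form a $\gamma$-sparse set, for any $1/\gamma\ll L$. We reveal this set at the outset. The linking lists of the other vertices remain independent, and Lemma~\ref{lem:branch} applies to them.

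The use of Haxell's theorem for linking is standard (see~\cite{Muy}), and conditioned random walks are used for this purpose in~\cite{BJ}. Here the walks run in the host, and Janson's inequality transfers them to the sprinkle.

\begin{lemma}\label{lem:link}
Let $1/\gamma'\ll1/\gamma\ll L$, and let $Z$ be a $\gamma$-sparse set containing the poor vertices. A \emph{request} consists of a piece and two of its slots, at distinct non-poor vertices of $Z$. Suppose that each vertex is involved in at most three requests.

Using one linking list per vertex and one sprinkle, whp we can join the slots of every request by a path in its piece, with the following properties. The paths project to paths of available edges in $H-R$, whose interiors are disjoint from each other and from $Z$. Their union has a $\gamma'$-sparse vertex set and a $\gamma'$-thin edge set.
\end{lemma}

\begin{proof}
Choose $s$ with $1/\gamma'\ll s\ll1/\gamma$. From each end of each request, grow a tree inside its piece, one level at a time, using Lemma~\ref{lem:branch} with singleton classes. Each node receives $r/48$ children, at new vertices outside $Z$. After a bounded number of levels, every tree has at least $s^2$ leaves. The set $Z'$ consisting of $Z$ and all tree vertices is $(1/s)$-sparse, and the tree edges are $(1/s)$-thin.

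From the leaves of each tree take $s$ disjoint groups of size $s$. Pair the groups at the two ends of a request to form $s$ \emph{tasks}. We will join the two groups of every task, using disjoint paths of the sprinkle.

Put $T=\lceil\log^4n\rceil$ and $h=\lceil\log^6n\rceil$. By \eqref{eq:exp} and Cheeger's inequality, simple random walk on a piece has spectral gap $\Omega(\log^{-2}n)$. After $T$ or more steps, its transition probabilities are within a factor $1\pm\frac12$ of the degree-proportional distribution on the appropriate side.

The \emph{route} of a task is defined by choosing a uniform leaf in each group and taking a random walk in the piece conditioned to join these leaves. Its length is $h-1$ or $h-2$, according to parity. A \emph{free walk} is an unconditioned walk from a uniform leaf of one group. We need three facts.
\begin{enumerate}[label=(\alph*),nosep]
\item If $T$ specified consecutive steps are omitted, the rest of a route has density at most $3$ with respect to two independent free walks, one from each end.
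\item A whole route has density at most $8n$ with respect to one free walk.
\item At a given time, the probability that the free walk is at a given vertex, summed over all groups, is $O(\log n/s)$.
\end{enumerate}
Facts (a) and (b) follow from mixing and reversibility. For (c), the sum of the initial distributions in one piece is at most $1/s$ at each slot. Degrees in the piece differ by a factor of at most four, so this sum stays at most $4/s$.

Fix a nonempty set $I$ of tasks and a vertex set $Y$ with $|Y|\le2h|I|$. Consider the route of a uniform task in $I$. Call it valid if it repeats no vertex, avoids $R$ and $Y$, and has its interior outside $Z'$. By (a) and (c), it is invalid with probability $O(h^2/D+h^2\log n/s)<1/2$. Let $P,P'$ be independent such routes conditioned to be valid, regarded as sets of arcs.

Put $\lambda=h\log^2n/s$ and fix $P$. Let $S$ be a nonempty set of step indices, forming $j$ maximal runs. We claim that
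\begin{equation}\label{eq:overlap}
 \mathbb P(\text{the steps of $P'$ indexed by $S$ lie in $P$})=O\bigl(\lambda^j(8e/D)^{|S|}/|I|\bigr).
\end{equation}
If $S$ misses $T$ consecutive steps, use (a). Otherwise $|S|\ge2\log n$, and we use (b) with $8n\le e^{|S|}$. For a free walk, each step in $S$ lies in $P$ with conditional probability at most $8/D$. By (c), the probability that its first run starts on $P$ is at most $\lambda$, even when summed over the tasks. Each later run is preceded by a step outside $S$ that lands on $P$, which has conditional probability at most $4h/D\le\lambda$. This proves \eqref{eq:overlap}.

An arc is sprinkled with probability $p\ge r/2D$. Summing over the starting points and lengths of the runs gives
\[
 \Delta=O\Bigl(\frac1{|I|}\sum_{j\ge1}\Bigl(h\lambda\sum_{i\ge1}(16e/r)^i\Bigr)^j\Bigr)=O(h\lambda/|I|).
\]
By Lemma~\ref{lem:janson}, no valid route is sprinkled with probability at most $\exp(-\Omega(|I|/h\lambda))$. For given $|I|$ there are at most $n^{3h|I|}$ choices of $(I,Y)$. So whp Theorem~\ref{thm:haxell} gives disjoint sprinkled routes for all tasks.

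For each request choose one of its $s$ routes uniformly, and extend it through the two trees. A vertex or edge lies on a chosen route with probability at most $1/s$, and each request contributes at most $h$ vertices. The sprinkled edges are whp $O(\log n)$-thin. The chosen routes are therefore whp $O(1/s)$-sparse and $O(\log n/s)$-thin.
\end{proof}

\section{The displacement process}\label{sec:process}

\begin{proposition}\label{prop:process}
Let $1/\tau\ll t_1\ll L$, and put $\ell=\lceil\tau^{-1}\log^2n\rceil$ and $\sigma=200\ell/t_1$. Let $U$ and $x$ be as in Lemma~\ref{lem:frac}. Let $Z$ be a set of vertices, each with at most one slot in $U$. Suppose that at every slot of $U$, the arcs whose other end is in $Z$ have $x$-weight at least $\tau/10$.

Using one list per vertex, whp we can find a matching $\pi$ of available arcs in the support of $x$, with no directed cycle, such that:
\begin{enumerate}[label=\textup{(\roman*)},nosep]
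\item $\pi$ is $3$-thin, and $|\ch{1_U-\deg\pi}X|\le\sigma\kappa(X)$ for all coarse $X$;
\item some $\sigma$-sparse set $Z^*$ contains every vertex with an unmatched slot in $U$, and every vertex outside $Z\cup Z^*$ is interior to a path of $\pi$ of length at most $2\ell$ with both ends in $Z$.
\end{enumerate}
\end{proposition}

Start with the empty matching $\pi_0$, and call unmatched slots of $U$ \emph{free}. Each free out-slot $a$ \emph{fires} at rate one. It chooses an in-slot $b$ with probability $x_{ab}$ and is matched to it. The previous partner of $b$, if any, becomes free. We stop at time $t_1$. This is a parallel form of the random-walk matching algorithms in~\cite{AV,GKK}.

\subsection{Linear statistics}

Put $y=y(t)=1/(1+t)$ and $\epsilon=1/t_1$, and choose $t_1\ll1/\eta\ll L$. An in-slot $b$ is hit at rate $Y_b=\sum_{a\text{ free}}x_{ab}$. Let $e(t)=\max_b|Y_b-y|$.

For a function $f$ from the out-slots of $U$ to $[0,1]$, with sum $|f|$, let $\Phi_f=\sum_{a\text{ free}}f(a)$. Its drift is
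\[
 -\Phi_f+\sum_{ab\in\pi_t}f(a)Y_b=-\Phi_f+(|f|-\Phi_f)(y\pm e).
\]
Let $m\ge|f|$. By Freedman's inequality, its martingale part stays within $\eta m$, except with probability $2\exp(-\eta^2m/8t_1)$. Subtract this part and $y|f|$ from $\Phi_f$, and call the difference $z$. Since $y'=-y^2$,
\begin{equation}\label{eq:ode}
 z(0)=0,\qquad z'=-(1+y)z\pm(e+2\eta)m.
\end{equation}

First take $f(a)=Dx_{ab}/2$ and $m=D/2$, for every $b$. Let $\bar z$ be the largest resulting value of $|z|/m$. Then $e\le\bar z+\eta$, so \eqref{eq:ode} gives $\bar z'\le3\eta$. Thus whp $e\le4\eta t_1\le\epsilon y$ throughout. Write $\mathcal G_t$ for the event that $e\le\epsilon y$ up to time $t$.

Next let $E$ be $\partial^+X$ or $\partial^-X$, for a coarse $X$. Let $f(a)$ be the $x$-weight of $E$ at $a$, and take $m=2\kappa(X)$. By \eqref{eq:ode}, $\Phi_f=yx(E)\pm O(\eta t_1m)$. The count $|\pi_t\cap E|$ has drift $\Phi_f-(y\pm e)|\pi_t\cap E|$. Stop this count if it exceeds $3\kappa(X)$, and bound its martingale part as before. We obtain whp
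\[
 |\pi_t\cap E|=(1-y)x(E)\pm O(\eta t_1^2\kappa(X))
\]
for all $t\le t_1$ and all $X$. So $\pi_{t_1}$ is $3$-thin and, by \eqref{eq:flux},
\begin{equation}\label{eq:charge}
 |\ch{1_U-\deg\pi_{t_1}}X|\le3\kappa(X)/t_1.
\end{equation}

The choices can be read from the lists. Accept an entry of the list at $a$, corresponding to $b$, with probability $Dx_{ab}/(1+1/\log n)$. Accepted entries have the required law, and whp every list has at least $r/2$ of them. While $\mathcal G_t$ holds, the number of displacements of a slot is dominated by a Poisson variable of mean $O(\log\log n)$. Hence whp no list runs out.

\subsection{A product bound}

\begin{lemma}\label{lem:product}
Let $\Sigma$ be a set of in-slots with $\sum_{b\in\Sigma}x_{ab}\le\epsilon$ for every $a$. Let $M$ be a matching with its in-slots in $\Sigma$. Let $A$ be a set of out-slots and $A'\subseteq\Sigma$, both avoiding $M$. The probability $P_t(M,A,A')$ that $\mathcal G_t$ holds, $M\subseteq\pi_t$, and all slots in $A\cup A'$ are free is at most
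\[
 \bar P_t=\prod_{ab\in M}(\alpha x_{ab})\cdot\beta^{|A|}\,y^{(1-\epsilon)|A'|},
 \qquad\alpha=1+20\epsilon,\quad\beta=(1+10\epsilon)y.
\]
\end{lemma}

\begin{proof}
The event is left when an in-slot of $M$ or $A'$ is hit, or when a slot of $A$ fires outside $\Sigma$. It can be entered in two ways: a firing creates an arc of $M$, possibly displacing a slot of $A$, or some other firing displaces a slot of $A$. Suppressing $A'$, the right derivative of $P=P_t(M,A)$ therefore satisfies
\begin{align*}
 P'\le{}&\sum_{ab\in M}x_{ab}\Bigl[P_t(M-ab,A+a)+\sum_{a'\in A}P_t(M-ab+a'b,\,A+a-a')\Bigr]\\
 &+(1+\epsilon)y\sum_{a\in A}\bigl[P_t(M,A-a)-P\bigr]
 -(1-\epsilon)\bigl(|A|+y|M|+y|A'|\bigr)P.
\end{align*}
This finite linear system has nonnegative off-diagonal coefficients, and $P_0\le\bar P_0$. It suffices to show that $\bar P$ is a supersolution. Substitute $\bar P$ on the right and divide by $\bar P_t(M,A)$. The double sum becomes $\sum_{ab\in M}\sum_{a'\in A}x_{a'b}\le\epsilon|A|$. The whole expression is at most
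\[
 |M|\Bigl(\frac\beta\alpha-(1-\epsilon)y\Bigr)
 +|A|\Bigl(\frac{1+\epsilon}{1+10\epsilon}-1+2\epsilon-y\Bigr)-(1-\epsilon)y|A'|.
\]
This is at most $-y|A|-(1-\epsilon)y|A'|=\bar P'/\bar P$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:process}}

Work at time $t_1$. An out-slot in $U$ \emph{fails} if following $\pi_{t_1}$ forwards from it does not arrive at $Z$ within $\ell$ arcs. Failure of an in-slot is defined by following arcs backwards. A failure has a \emph{witness} starting at that slot, of one of three kinds:
\begin{itemize}[nosep]
\item a path of $\ell$ arcs that avoids $Z$ after its first vertex;
\item a shorter such path, possibly trivial, ending at a free slot;
\item a cycle of length at most $\ell$.
\end{itemize}
Give each possible witness the value $\bar P$ from Lemma~\ref{lem:product}. The witnesses in one direction with a given first arc $ab$ have total value at most
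\[
 \alpha^\ell x_{ab}\bigl((1-\tau/10)^{\ell-1}+2\ell y+2\ell/D\bigr)\le5\ell yx_{ab}.
\]
The trivial witness has value at most $2y$.

Assign weights $\omega\in[0,1]$ to the possible witnesses, and let $\mu\ge\max\{\sum\omega\bar P,\ell yL\}$. Put $q=\lfloor\epsilon\mu/10\ell^2\rfloor$. We claim that
\begin{equation}\label{eq:tail}
 \mathbb P\bigl(\mathcal G_{t_1}\text{ holds and the occurring witnesses have weight at least }8\mu\bigr)\le2\cdot4^{-q}.
\end{equation}
Fix an outcome in this event. Each vertex lies on at most $2(\ell+1)$ occurring witnesses. Select $q$ vertex-disjoint occurring witnesses successively, each with probability proportional to $\omega$ among those still allowed. The excluded weight never exceeds $2(\ell+1)^2q\le4\mu$. So at each step a witness is selected with probability at most $\omega/4\mu$, and a vertex is covered with probability at most $(\ell+1)/2\mu$.

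By the Chernoff bound, with probability at least $1/2$ no vertex has more than $\epsilon D/2$ covered neighbours. Call a sequence of disjoint witnesses with this property admissible. We have shown that the sum of $\prod\omega$ over occurring admissible sequences is at least $(4\mu)^q/2$. Lemma~\ref{lem:product} applies to each admissible sequence, with $\Sigma$ the set of in-slots of its vertices. So the expectation of that sum on $\mathcal G_{t_1}$ is at most $\mu^q$. Markov's inequality proves \eqref{eq:tail}.

Let $Z^*$ be the set of vertices with a failing slot. For a test $w$, weight each witness by the value of $w$ at its first vertex, and take $\mu=12\ell yw(V)$. By \eqref{eq:tail}, whp $Z^*$ is $96\ell y$-sparse. For a coarse $X$, give weight one to the forward witnesses whose first arc is in $\partial X$, and take $\mu=12\ell y\kappa(X)$. This shows that whp the arcs of $\pi_{t_1}$ with failing out-slots are $96\ell y$-thin.

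A directed cycle of $\pi_{t_1}$ avoids $Z$, so all its slots fail. Delete one arc from each such cycle to obtain $\pi$. Property (i) follows from \eqref{eq:charge}, and (ii) from the definition of failure. \qed

\section{Proof of Theorem~\ref{thm:tech}}\label{sec:tech}

Choose
\[
 1\ll1/\delta_3\ll1/\delta_2\ll1/\delta_1\ll1/\tau\ll1/\delta,\ t_1\ll L.
\]
The construction has boundedly many random steps, each succeeding whp. We first build a sparse network. Any cycle cover that contains this network, and all of whose cycles meet it, can be merged into a Hamilton cycle. We then find such a cover.

\subsection{The network}

Poor vertices count as used from the start. If the used vertices form a $\gamma$-sparse set, with $1\ll1/\gamma\ll L$, we can choose $\gamma|Q|\log^2n$ \emph{fresh} slots of each sign in every piece $Q$. They lie at distinct unused vertices, which form a $\gamma\log^4n$-sparse set. To see this, select each vertex with probability $\frac12\gamma\log^4n$, and allot it to a random one of its at most $40\log n$ slot--piece incidences. Each side of $Q$ has at least $|Q|/5$ slots, so the Chernoff bounds apply.

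\paragraph{Step 1: bridges, ports, and terminals.}
Use one list and Lemma~\ref{lem:branch} to extend each path of $F$ by one edge at both ends, so that its ends are not poor. Now (F1) and (F2) hold with $\tau$ in place of $\delta$, and (F3) is unchanged.

Thin one sprinkle to obtain points of five types, each with intensity $\tau/D$ per arc. Their ends are $O(\tau)$-sparse and their arcs are $O(\tau)$-thin. Scan the points in random order. Accept an arc if it is outside $R$ and both its vertices are unused, and then mark these vertices as used. The accepted arcs form five sets
\[
 M_{\rm br},\quad M_{\rm on},\quad M_{\rm off},\quad M_{\rm po},\quad M_{\rm te}.
\]
Throughout the scan, all but an $O(\tau)$ fraction of each coarse cut remains acceptable. The same holds for the $D^2$ arcs at the neighbours of any slot. The Chernoff bounds give:
\begin{enumerate}[label=(M\arabic*),nosep]
\item every slot has at least $\tau D/4$ neighbours among the slots of $M_{\rm po}$, and as many among the slots of $M_{\rm te}$;
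\item every nonempty coarse cut contains an arc of $M_{\rm br}$;
\item $|M_{\rm off}\cap\partial^+X|+|M_{\rm on}\cap\partial^-X|\ge\tau\kappa(X)/4$ for every coarse $X$.
\end{enumerate}
The paths of $F$ and the arcs of $M_{\rm br}$ are \emph{bridges}. The slots of $M_{\rm on}\cup M_{\rm off}\cup M_{\rm po}$ are \emph{ports}, and those of $M_{\rm te}$ are \emph{terminals}.

\paragraph{Step 2: gadgets.}
For each cell, call a set of its ports \emph{correct} if its number of out-slots minus its number of in-slots is the same as for the set of its ports not covered by $M_{\rm on}$. We construct a bipartite \emph{gadget} containing the ports of the cell. Whenever ports are deleted so that a correct set remains, the gadget will have a perfect matching. The idea of embedding such a flexible template goes back to Montgomery~\cite{Mon}.

Suppose that the cell has $m$ ports. Take a Bene\v s network with between $2m$ and $4m$ inputs. Split each internal node into an in-node and an out-node joined by an edge. Identify the out-ports with inputs and the in-ports with outputs. Keep just enough further inputs or outputs to balance a correct set, and delete the others. A family of disjoint paths, together with the splitting edges of the unused nodes, gives the required matching. This graph has maximum degree three and $O(m\log n)$ nodes.

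Place the nodes other than ports at fresh slots of the appropriate signs in the piece of the cell. Replace the edges by paths, using Lemma~\ref{lem:link} with $\gamma'=\delta_1$. These paths join slots of opposite signs and so have odd length. The matching property is therefore preserved. All slots of the resulting graphs, including the ports, are \emph{gadget slots}.

\paragraph{Step 3: anchors and switches.}
We designate the following slots as \emph{anchors}, and assign each to a piece containing a slot of its vertex.
\begin{itemize}[nosep]
\item For each gadget slot, take the other slot of its vertex, assigned to the piece of the gadget.
\item For each slot of $M_{\rm br}\cup M_{\rm te}$, take the other slot of its vertex, assigned to the home of the first slot.
\item Take the two unused end slots of each path of $F$, assigned to their homes.
\item In each component of $H$, take both slots of one unused vertex, assigned to their homes.
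\item In each piece, take two fresh slots, assigned to that piece.
\end{itemize}
A piece $Q$ has $m_Q$ anchors, where $2\le m_Q=O(\delta_1|Q|)$. Choose $m_Q-1$ pairs of fresh slots in $Q$. Join each pair twice, using Lemma~\ref{lem:link} with $\gamma'=\delta_2$. This gives disjoint even cycles of available edges.

Each cycle will become a \emph{switch}, a variant of the comparator in~\cite{Muy}. Write it as $v_0v_1\cdots v_{j-1}v_jv'_{j-1}\cdots v'_1$, and add disjoint paths, called rungs, from $v_i$ to $v_i'$ for $2\le i<j$. The rungs and the perfect matching of the cycle containing $v_0v_1$ form two \emph{segments}: the edge $v_0v_1$ and a path from $v_1'$ to $v_j$. \emph{Flipping} the switch means passing to the other perfect matching. This gives the edge $v_0v_1'$ and a path from $v_1$ to $v_j$, on the same vertices. If the segments lie on different cycles of a cycle cover, flipping merges these cycles.

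Number the anchors and switches of each piece. The $i$th \emph{hub} is a path that starts at the vertex of the $i$th anchor. It traverses the second segment of switch $i-1$, then the first segment of switch $i$, and stops; a switch that does not exist is skipped. One application of Lemma~\ref{lem:link}, with $\gamma'=\delta_3$, supplies all rungs and connecting paths. Orient each hub so that it uses its anchor.

Let $N$ be the union of the bridges and hubs. It is a directed linear forest that uses no gadget slot or terminal, although it contains their vertices. Each of its components contains a hub.

\begin{lemma}\label{lem:merge}
Suppose that a perfect matching of the slots contains $N$, and that each of its cycles meets $V(N)$. Then flipping some switches turns it into an undirected Hamilton cycle containing $F$.
\end{lemma}

\begin{proof}
As long as some unflipped switch has its segments on different cycles, flip it. Vertex sets of cycles only merge, and the other switches remain intact. At the end, all hubs of a piece have their vertices on one cycle. By (M2), this cycle is the same for all pieces in a component of $\widehat H$. The vertices with two anchors make it the same for all pieces over a component of $H$. By (F3), it is the same for all pieces. Every original cycle contained a hub, so only one cycle remains.
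\end{proof}

\subsection{Completing the cycle cover}

\paragraph{Step 4: the bulk.}
Let $U$ consist of the slots that are neither gadget slots nor used by $N$. The gadget slots have a perfect matching consisting of $M_{\rm on}$ and gadget edges. So $1-1_U$ is the sum of $\deg F$ and the degree function of an $O(\delta_3)$-thin set. Also $V(N)$ is $O(\delta_3)$-sparse. Hence Lemma~\ref{lem:frac} applies to $U$.

The terminals lie in $U$. By (M1), Proposition~\ref{prop:process} applies with $Z=V(N)$. It gives $\pi$, $Z^*$, $\ell$, and $\sigma$. Call a path of $\pi$ of length at most $2\ell$ with both ends in $V(N)$ a \emph{strand}. The strands are vertex-disjoint.

\paragraph{Step 5: moving free slots to ports.}
A free out-slot $a$ can be moved as follows. Take an entry $v$ of its list that is interior to a strand, with predecessor $u$. Replace $u^+v^-$ by $av^-$, so that $u^+$ becomes free. We call $u^+$ a child of $a$. Children of in-slots are defined symmetrically.

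Grow a tree of children from each free slot, without yet changing $\pi$. Treat the out-slots first and then the in-slots, using the two remaining lists. At each level apply Lemma~\ref{lem:branch}, with the strands as classes and all other vertices as singletons. Avoid $V(N)\cup Z^*$ and all classes hit earlier. Every node then has at least $r/2$ children, and no strand is entered twice.

After a number of levels depending only on the exponent of $\tau$, each tree has at least $\tau^{-1}\log^2n$ leaves. Each level multiplies the sparsity parameter by $O(r\ell)$. Since $1/\tau\ll t_1$, all classes hit and all list edges revealed, including those from the leaves, are respectively $(\tau/\log n)$-sparse and $(\tau/\log n)$-thin.

The arcs of $\pi$ at the entries are also $(\tau/\log n)$-thin. Indeed, when the lists of a $\gamma$-sparse set are revealed, a given vertex is an entry at most $r\gamma$ times in expectation. As $\pi$ is $3$-thin, these arcs are whp $O(r\gamma)$-thin.

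Reveal the lists of the leaves, one tree at a time. By (M1) and sparsity, each entry gives an arc outside $R$ to a still unclaimed slot of $M_{\rm po}$ with probability at least $\tau/5$. So whp every tree can claim such a port. In each tree, perform the moves from the root to the successful leaf, and add the arc to the port.

Let $P$ be the set of claimed ports. We obtain a perfect matching $\pi'$ of $U\cup P$. By \eqref{eq:flux} and Proposition~\ref{prop:process}(i),
\begin{equation}\label{eq:ports}
 |\ch{1_P}X|=O(\tau\kappa(X)/\log n)\qquad\text{for all coarse }X.
\end{equation}
Moreover, every directed cycle of $\pi'$ meets $V(N)$. Such a cycle must use a new arc, since $\pi$ has no cycles. A new arc either meets a port or enters a strand. That strand is cut nowhere else, so the cycle follows it to an end in $V(N)$.

\paragraph{Step 6: rebalancing the cells.}
Form a digraph on the cells with unit capacities. An arc of $M_{\rm off}$ is directed from the cell of its out-slot to the cell of its in-slot. An arc of $M_{\rm on}$ is directed the other way. By (M3), \eqref{eq:ports}, and Theorem~\ref{thm:gale}, there is an integral flow with net outflow $-\ch{1_P}X$ at each cell $X$.

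Starting with $M_{\rm on}$, remove its arcs that carry flow and add the arcs of $M_{\rm off}$ that carry flow. The resulting set $M$ satisfies
\[
 \ch{\deg M+1_P}X=\ch{\deg M_{\rm on}}X
\]
on every cell. Thus the ports outside $P$ and not covered by $M$ form a correct set in each cell. The corresponding gadget matchings, together with $M$, $\pi'$, and $N$, form a perfect matching of all slots. A cycle avoiding $V(N)$ would lie in $\pi'$, which is impossible. Lemma~\ref{lem:merge} completes the proof. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Put an independent Poisson process of rate $1/2d$ on each arc of $\widehat G$. Let $G^t$ consist of the edges that have a point on either arc by time $t$. This realizes the random subgraph process, and $G^t$ is distributed as $G_p$ with $p=1-e^{-t/d}$.

For $p$ as in Corollary~\ref{cor:limit}, the number of vertices of degree less than $2k$ tends to a Poisson variable of mean $e^{-c}/(2k-1)!$. Indeed, the probability that $j$ given vertices have such degrees lies between $\mathbb P(\mathrm{Bin}(d,p)<2k)^j$ and $\mathbb P(\mathrm{Bin}(d-j,p)<2k)^j$, the lower bound being Harris's inequality. This determines the factorial moments. So the corollary follows from the theorem. It also follows that the time $t^*$ at which the minimum degree reaches $2k$ lies whp in $[0.99\log n,2\log n]$.

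Choose $1\ll1/\delta\ll L\ll d$. Apply Lemma~\ref{lem:atom} repeatedly, with $\Gamma=\operatorname{Aut}(G)$. After at most $\log_2(2n)$ rounds we reach an invariant $L$-solid spanning subgraph $H$ of degree $D\ge d-L^2$. Call the edges outside $H$, and their arcs, \emph{weak}. We will construct edge-disjoint linear forests $F_1,\dots,F_k$ in $G^{t^*}$ satisfying (F1)--(F3).

\subsection{Vertices with few edges}

Put $r=\lfloor10^{-4}k^{-1}\log n\rfloor$. A point is \emph{early} if it lies on an arc of $\widehat H$ and arrives by time $0.98\log n$. Let $B$ be the set of vertices that are the tail of fewer than $8kr$ early points. Vertices belong to $B$ independently, each with probability at most $n^{-0.48}$. Also, a vertex has degree at most $4k$ at time $0.98\log n$ with probability at most $n^{-0.97}$. Both bounds survive ignoring a bounded number of edges.

The expected number of copies of a fixed tree in $G^{2\log n}$ is at most $n(\log n)^{O(1)}$. First moment bounds therefore show that whp, in this graph,
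\begin{itemize}[nosep]
\item each vertex of $B$ is within distance two of at most one other vertex of $B$;
\item two such vertices both have degree more than $4k$ at time $0.98\log n$.
\end{itemize}
So we can give every $v\in B$ its own $2k$ neighbours in $G^{t^*}$, all outside $B$. Use its first $2k$ edges if no other vertex of $B$ is within distance two. Otherwise choose greedily among its edges present at time $0.98\log n$. Pair these edges to obtain edge-disjoint forests $F_1^B,\dots,F_k^B$. Each consists of directed paths of length two whose middle vertices are exactly the vertices of $B$. They depend only on $B$ and the points on arcs meeting $B$.

Let $S$ be the set of edges of $G^{2\log n}$ that meet $B$. Whp $B$ is $\delta^2$-sparse. Condition on the numbers of early points and of other points up to time $2\log n$ at each tail. Whp these numbers are all at most $10\log n$. The heads of the points are then independent, and take any given value with probability at most $2/d$. Each vertex is joined to $B$ by $O(\delta^2\log n)$ points in expectation. The Chernoff bounds show that whp $V(S)$ is $(\delta/2)$-sparse, $S\cap E(H)$ is $(\delta/2)$-thin, and no vertex has more than $r$ early points with heads in $B$.

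\subsection{Weak edges}

If $H=G$, take $F_i=F_i^B$. Otherwise each component of $\widehat H$ has fewer than $Ld$ slots. Contract these components in $\widehat G$ to obtain a multigraph $\mathcal K$. Its edges are the weak arcs, and its degrees are at most $L^3d$. In this subsection, cuts are taken in $\mathcal K$.

Since $G$ is not $10^4k$-fragile, Lemma~\ref{lem:atom} shows that $G$ is $5000k$-solid. Here we use that the double cover of a connected graph has two components if the graph is bipartite, and one otherwise. Hence each component of $\mathcal K$ is $5000kd$-edge-connected. The weights of Theorem~\ref{thm:cuts}(ii) satisfy
\[
 \frac1{L^3d}\le u_e\le\frac1{5000kd}.
\]
They are invariant under a group that is transitive on slots. So each node of $\mathcal K$ has weighted degree at most two, and $\deg u$ is constant on slots. A component of $\widehat H$ has equally many slots of each sign, so \eqref{eq:flux} gives $u(\partial^+X)=u(\partial^-X)$ for every set $X$ of nodes.

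For a nonempty proper subset $X$ of a component of $\mathcal K$, put $\mu_X=100u(\partial^+X)\log n$. By Theorem~\ref{thm:cuts}, events that fail with probability $O(e^{-\mu_X/3})$ hold whp for all such $X$ at once.

From the points up to time $0.98\log n$ on weak arcs avoiding $B$, take $2k$ independent subsamples. The first $k$ have intensity $100u_e\log n$ on $e$, and the other $k$ have intensity $2000u_e\log n$. This is possible because the total is at most $0.42\log n/d$. Scan the sampled points in random order. Accept an arc if its vertices avoid $V(S)$ and all arcs accepted earlier. Call the resulting sets $E_1,\dots,E_k$ and $E'_1,\dots,E'_k$.

The weak arcs at a vertex have total $u$-weight at most $L^2/d$. The Chernoff bounds therefore give the next two estimates, with failure probability $\exp(-u(\partial X)d/L^{O(1)})$.
\begin{itemize}[nosep]
\item The arcs meeting $B$ carry at most an $L^{-4}$ fraction of $u(\partial X)$.
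\item The arcs meeting $V(S)$ or an end of a sampled arc carry at most a quarter of $u(\partial X)$.
\end{itemize}
By the first estimate and the lower bound on $u_e$, the expected number of arcs of $S$ in $\partial X$ is at most $u(\partial X)$. By the second, at least half of $u(\partial^+X)$ remains acceptable during the scan. So whp, for all $X$ and $i$,
\[
 |S\cap\partial X|\le\mu_X,\qquad
 1\le|E_i\cap\partial^+X|\le2\mu_X,\qquad
 5\mu_X\le|E'_i\cap\partial^+X|\le40\mu_X.
\]
Passing to complements gives the same bounds for $\partial^-X$.

It follows that $|\ch{\deg(F_i^B\cup E_i)}X|\le3\mu_X$. By Theorem~\ref{thm:gale}, there is $E_i''\subseteq E_i'$ such that the degree function of
\[
 F_i=F_i^B\cup E_i\cup E_i''
\]
has charge zero on every component of $\widehat H$. Taking $X$ to be a single node shows that each such component meets only $O(\log n)$ weak arcs of $F_i$. Every test is supported on one component of $H$ and has total weight at least $L$. So (F1) and (F2) hold. The arcs of $E_i$ are paths of $F_i$ and cross every nonempty cut of $\mathcal K$, which gives (F3).

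\subsection{Finding the cycles}

The forests are determined by the following data: the number of early points at each tail, all points on arcs meeting $B$, and all points on weak arcs. From now on condition only on these data.

Each $v\notin B$ has at least $7kr$ early points whose heads are independent and uniform in $N_H(v)\setminus B$. Insert dummy entries from $N_H(v)\cap B$ with the appropriate probability, to obtain $7k$ independent lists at $v$. The points in the time interval $(0.98\log n,0.99\log n]$ provide $4k$ independent sprinkles on $H-B$. Complete these with dummy lists at the vertices of $B$ and dummy points on the arcs meeting $B$.

Apply Theorem~\ref{thm:tech} to $F_1,\dots,F_k$ in turn, each time with new lists and sprinkles. Let $R$ consist of the edges of $H$ in the earlier cycles. It has degree at most $2k$, and it is $(\log n)^2$-thin because whp $G^{2\log n}\cap H$ is.

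Every vertex of $B$ is interior to $F_i$, so the $i$th cycle uses no dummy edge and lies in $G^{t^*}$. Its edges outside $F_i$ are not weak and avoid $B$, so they belong to no $F_j$. The $k$ Hamilton cycles are therefore edge-disjoint. \qed

\section{Concluding remarks}

\subsection{Fragile hosts}

The following hosts arise from a multigraph by replacing vertices with cliques, a construction used by Bryant and Dean~\cite{BD} for Hamilton decompositions.

\begin{proposition}\label{prop:ring}
For every fixed $C\ge3$, there are $1$-fragile hosts with $n\to\infty$ and $d\ge(\log n)^C$ for which whp the first graph of minimum degree $2k$ in the process is disconnected.
\end{proposition}

\begin{proof}
Take an even $d$ with $(\log n)^C\le d\le n^{o(1)}$. Arrange $n/d$ copies of $K_d$ in a ring, and split each into two halves. Match the second half of each clique to the first half of the next. The resulting graph is connected, vertex-transitive, $d$-regular, and $1$-fragile. At time $1.5\log n$ the minimum degree is whp at least $2k$. However, the $n/d$ matchings are entirely absent independently, each with probability $n^{-3/4}$. Whp at least two are absent, which disconnects the graph.
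\end{proof}

Non-fragility was used only to fit the samples of weak arcs into the time available. Thus any failure of the hitting time statement at these degrees comes from cuts of $O(kd)$ arcs in the double cover.

\subsection{Further questions}

\begin{problem}
For fragile hosts, describe the hitting time of Hamiltonicity in terms of the minimum degree and the quotient by the exceptional block system.
\end{problem}

\begin{problem}
How far can the degree condition in Theorem~\ref{thm:main} be lowered? In particular, does the theorem hold whenever $d\ge\log n$?
\end{problem}

Our analysis of the displacement process needs every neighbourhood average to be accurate to a large negative power of $\log n$. This is one reason why the proof requires a large exponent $C$.

\end{document}
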